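\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathcal B}
\newcommand{\E}{\mathbf E}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
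\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\me}{\mathrel{{-}{=}}}
\newcommand{\pme}{\mathrel{{\pm}{=}}}

\begin{document}

\title[H\'enon-like renormalization in high dimension]
{Renormalization of H\'enon-like maps in high dimension:\\
open sets of flows without closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A renormalization operator with no unstable direction is constructed for a class of strongly dissipative H\'enon-like maps of high dimension. Every map in a $C^r$-open set is infinitely renormalizable, has no periodic orbit in its domain, and keeps a fixed ball in that domain forever. It follows that an attractor without closed orbits can persist under all small smooth perturbations of a flow. Moreover, every closed manifold of zero Euler characteristic and high enough dimension, in particular every large odd-dimensional sphere, carries an open set of smooth vector fields with neither zeros nor closed orbits.
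\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The universality found by Feigenbaum \cite{F} and by Coullet and Tresser \cite{CT} is explained by a hyperbolic fixed point of renormalization. Collet, Eckmann and Koch \cite{CEK} carried this explanation over to strongly dissipative maps of higher dimension, and Gambaudo, van Strien and Tresser \cite{GST} found the attracting Cantor set. De Carvalho, Lyubich and Martens \cite{CLM} developed the theory for H\'enon-like maps and described the geometry of the attractor (see also \cite{GT} for other self-similar maps in higher dimension, and \cite{Ya} for the non-perturbative theory). This attractor contains no periodic point. It is nevertheless tied to periodic motion in two ways: it is a limit of saddle cycles, and it exists only on a stable manifold of codimension one.

One would like to know whether such ties are unavoidable, that is, whether a typical smooth system must have a periodic orbit at all. For flows on spheres the question goes back to Seifert \cite{Se}. Nonsingular vector fields without closed orbits were constructed by Wilson \cite{W} in dimension at least four, and by Schweitzer \cite{Sc}, Harrison \cite{Ha} and K.~Kuperberg \cite{Ku} in dimension three. By Pugh's theorem \cite{P}, all such fields are exceptional in the $C^1$ topology. In the smooth topology, creating a closed orbit \emph{somewhere} is the weakest form of the closing problem \cite[Problem 10]{Sm}. Positive results are known in low dimension for Reeb flows and Hamiltonian maps \cite{I,AI}. Herman \cite{He} found Hamiltonian flows on tori for which a band of energy levels stays free of closed orbits, but only under Hamiltonian perturbations.

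\medskip
In this paper renormalization is used to answer the question in high dimension. There is an integer $r$ with the following property (Theorem~\ref{main}):

\smallskip
\emph{Every closed manifold of zero Euler characteristic and dimension at least $244$ carries a $C^\infty$ vector field such that no vector field $C^r$-close to it has a zero or a closed orbit.}
\smallskip

\noindent
Thus, on large odd-dimensional spheres, Seifert's question has a negative answer on an open set of smooth vector fields. The building block is a field on a solid torus, pointing inward along the boundary, whose attractor stays free of closed orbits under all $C^r$-small perturbations (Theorem~\ref{attractor}).

These flows are made from H\'enon-like maps
$$
F(x,y)=\bigl(f(x)+v(x,y),\ w(x,y)\bigr),\qquad x\in\R^{120},
$$
defined on a finite union of boxes, where $f$ is polynomial on each box and $v,w$ are small. As in \cite{CLM}, the renormalization $RF$ is a return map written in a non-linear chart, and the degenerate maps $(f(x),0)$ organize the picture. The difference is that $R$ has \emph{no unstable direction}: it maps a whole neighborhood of a degenerate map into itself (Theorem~\ref{renorm}). Every map in this neighborhood has no periodic orbit, and there is a ball whose orbit never leaves the boxes (Theorem~\ref{local}).

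\begin{rem}
Both properties are needed. An isolated aperiodic set that attracts no open set can be inserted into a flow, but it does not remove the closed orbits of that flow in a stable way. Those orbits have to be captured, and so the aperiodic set must have a basin whose interior survives every perturbation.
\end{rem}

It is convenient to think of $F$ as a computer whose registers are the coordinates of $x$. The macroscopic values of the registers hold the state of a program. Their deviations, on a small scale $\si$, hold the state of $RF$, and the program applies $f$ to these deviations. Three mechanisms make this stable.

First, a smooth perturbation seen on the scale $\si$ is a polynomial of bounded degree, up to a very small remainder. So the errors of $RF$ are systematic, and the program of $RF$ can measure and cancel them (\S\S\ref{cancel}, \ref{routines}, \ref{contraction}). Second, any departure from the program is amplified irreversibly, so that every complete orbit of $F$ comes from an orbit of $RF$ (\S\ref{descent}). Third, the program reads its next instruction from the state of $RF$, and it begins by contracting the deviations into the initial state of $RF$. This produces the captured ball (\S\S\ref{words}, \ref{descent}).

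\medskip
Several ideas come from elsewhere. Stability through a hierarchy of self-simulations is the principle of G\'acs's cellular automata \cite{Ga} and of the fixed-point tilings of Durand, Romashchenko and Shen \cite{DRS}. The cancellation of systematic errors by composing faulty operations is modeled on dynamically corrected gates in quantum control \cite{KV}. Polynomials are evaluated in registers of unknown content by the method of Ben-Or and Cleve \cite{BC}. The last step is a variant of Wilson's plug \cite{W}.

The dimension and the smoothness are not optimized, and the method says nothing about $S^3$ or about the planar problems listed in \cite{CLM}. Some remaining questions are collected in \S\ref{problems}.

\section{General notation and terminology}\label{notation}

The construction depends on a large integer $n=2^\ell$. We put $\nu=2^n$ and use the scales
$$
\tau=\nu^{-3},\qquad \rho=\nu^{-4},\qquad \si=\nu^{-c_0-8},\qquad \kappa=M^{-6},\qquad \eta=\nu^{-1/(3K)}.
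$$
The choices are made in the order
$$
c_0,\ M,\ \Gamma,\ \eps,\ r,\ K,\ d,\ J,\ \text{graph},\ \text{routines},\ \text{flowchart},\ \text{tables},\ n.
$$
Here $c_0,r,K,d,J$ are integers, and $M,\Gamma,\eps^{-1}$ are fixed integer powers of $\nu$. Each is large in terms of the preceding ones. In particular, $\Gamma\ge M/(\si\kappa)$, and $K$ is even with $\si^{-1/K}\le\nu^{1/5}$.

Constants $C$ may depend on everything except $n$. These constants and the powers of $n$ are $\nu^{o(1)}$. In $\Gamma^{O(1)}$ the exponent does not depend on $\eps$ or on any later choice, and $\eps$ is so small that every such factor below is less than $\eps^{-1/10}$. A quantity is \emph{negligible} if it is at most
$$
\Gamma^{O(1)}\bigl(\nu^{-r}+\nu^{-K}+\eta^{J}\bigr).
$$
We take $r,K,J$ so large that negligible quantities are less than $\eps^2$.

The map that adds $P$ to the coordinate $x_i$ is written $x_i\pe P$. Let $\F=\Q(\sqrt2)$. A \emph{jet} of a map is its $J$-jet at $0$. The space of $(J-1)$-jets of vector fields at $0$ is denoted by $V$, and $\Phi^*u=(D\Phi)^{-1}u\circ\Phi$. The \emph{norm of a polynomial} on $\R^m$ is its supremum on the complex polydisk of radius $n^2$.

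If $x_{t+1}=f_t(x_t)$ for $0\le t<L$, and $f_t$ is replaced by $f_t+v_t$, the \emph{first-order error} of the composition is
$$
\sum_t D(f_{L-1}\circ\dots\circ f_{t+1})(x_{t+1})\,v_t(x_t).
$$
Special terms are listed in \S\ref{list}.

\section{H\'enon-like systems}\label{systems}

In this section we describe a finite directed graph and attach a polynomial map $f_e$ of $\R^m$ to each edge $e$. Some of these polynomials, and the domains of all of them, will be specified in \S\ref{words}.

\subsection{Registers and letters}
Let $m=120$ and $\R^m=Z_0\times\dots\times Z_5$, with indices mod $6$. The coordinates are called \emph{registers}. Each \emph{block} $Z_k$ has twenty of them: a \emph{position} $S\in\R^3$, ten \emph{counters}, a vector $a\in\R^5$, and two \emph{alarms} $z,z'$.

Every object below has a \emph{type} $k$. For an object of type $k$, the registers of $Z_k$ are \emph{private} and the others are \emph{public}. The symbols $S,a,z,z'$ refer to $Z_k$, and $x_1,x_2,x_3$ denote the position registers of $Z_{k+1}$. There are three kinds of \emph{letters} of type $k$.

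\smallskip\noindent
\emph{Gates} act on the public registers. They are:
\begin{itemize}
\item the identity, and the translations of one register by $\pm1$;
\item the multiplications of one register by $-1$, $2^{\pm1}$ or $2^{\pm1/2}$;
\item the shears $x_i\pe cx_j$ of two public registers, where $c$ lies in a finite set $\mathcal C=-\mathcal C\subset\Q$ containing $1$, except the shears that connect $Z_{k+2}$ with $Z_{k+4}$;
\item the quadratic shears $q^{\pm1}\colon x_1\pme x_2x_3$, and the \emph{fold} $x_1\mapsto x_1^2$;
\item the small translations $\theta^\pm\colon x_1\pme\si$.
\end{itemize}

\noindent
\emph{Ticks} change one coordinate of $S$ by $\pm1$, and at most one private counter by $\pm1$.

\smallskip\noindent
The two \emph{handovers} act as the identity and change the type to $k\pm1$.

\subsection{The graph}
The vertices of the graph are called \emph{sheets}. A \emph{branch} is a sheet with two outgoing edges, both carrying the identity map. They are labeled by the values $0$ and $1$ of a linear form, the \emph{bit} of the branch. All other sheets have one outgoing edge.

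The \emph{guard} for $a=a^0$ is the pair of consecutive edges
\begin{equation}\label{guard}
z\pe\nu\bigl(z'^K+|a-a^0|^K\bigr),\qquad z'\pe\nu z^K .
\end{equation}
Let $\iota(a)=(-a_1,-a_2,-a_3,1-a_4,-a_5)$. For a polynomial $P$ that does not depend on $a,z,z'$, the \emph{gadget} of $P$ is the following subgraph.
\begin{enumerate}[(1)]
\item The guard for $a=0$.
\item The \emph{table} edge $a_1\pe P$.
\item A branch with bit $a_4$.
\begin{itemize}
\item On the side $0$: a branch with bit $i=a_1$; the guard for $a=(i,0,0,0,0)$; $a_5\pe i$; $\iota$; return to (2).
\item On the side $1$: a branch with bit $i=-a_5$; the guard for $a=(0,0,0,1,-i)$; $a_5\pe i$; $\iota$; leave through the exit $i$.
\end{itemize}
\end{enumerate}
If $a=0$ and $P=i\in\{0,1\}$, the gadget passes twice through the \emph{same} table edge, restores $a$, and leaves through the exit $i$. We call $i$ the \emph{outcome}. A \emph{selecting} gadget has both outcomes. In a \emph{checking} gadget the parts with $i=1$ are omitted.

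Each type has two distinguished sheets $o_k$ and $o_k'$. Ticks lead from $o_k$ to $o_k'$, gates from $o_k'$ to $o_k$, and handovers from $o_k$ to $o_{k\pm1}$. From each of $o_k,o_k'$ grows a binary tree of selecting gadgets, whose leaves are the letters available there. Each leaf is followed by two rounds of five checking gadgets, one for each public block, and then by one edge carrying the map of the letter. The graph does not depend on the polynomials $P$.

Let $\bar f_e$ be obtained from $f_e$ by replacing the guard edges with the identity, and a table edge with $a_1\pe i$, where $i$ is the outcome. First-order errors will always be computed for the maps $\bar f_e$. If we also replace $\theta^\pm$ with the identity, we get the motion of the \emph{coarse point}. The difference $\xi$ between a point and the coarse point is its \emph{deviation}.

\subsection{Systems}
We will choose domains $\DD_e\subset\R^m$ so that the two edges leaving a branch have disjoint domains. Fix a Euclidean space of any positive dimension for a variable $y$.

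\begin{defn}
A \emph{H\'enon-like system} $F$ is a family of $C^r$ maps
$$
F_e(x,y)=\bigl(f_e(x)+v_e(x,y),\,w_e(x,y)\bigr),\qquad x\in\DD_e,\ |y|\le1.
$$
It acts on the disjoint union of the sheets: a point on the initial sheet of $e$ that lies in the domain of $F_e$ is sent to the terminal sheet of $e$. An \emph{orbit} is required to stay in these domains.
\end{defn}

\section{Cancellation of errors}\label{cancel}

This section is algebraic. We show that polynomial errors in the gates, even if they depend polynomially on time, can be cancelled to first order by composing the faulty gates themselves. The type is fixed and only the public registers appear.

\subsection{Coboundaries}
A \emph{string} is a finite sequence of gates other than $\theta^\pm$, executed at consecutive integer times. An \emph{error} is a family $w=(w_g(t,x))$ of polynomial vector fields, one for each such gate $g$. Let $\LL$ be the space of errors of degree at most $d+1$ over $\F$. The identities obtained below are linear, so they also hold for real errors. A polynomial field $\alpha(t,x)$ has the \emph{coboundary}
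$$
(\delta\alpha)_g(t,x)=\alpha(t+1,g(x))-Dg(x)\,\alpha(t,x).
$$

Put $\hat w_g=w_g-Dg\cdot w_{\id}$. Let $T_j$ be the unit translation of the $j$-th register and $I_j$ its change of sign. Define a polynomial field $\alpha=\alpha_w$ by
\begin{equation}\label{alpha}
\begin{aligned}
\alpha_j(t+1,0)&=\tfrac12\,\hat w_{I_j}(t,0)_j,\\
\alpha(t+1,x+e_j)-\alpha(t+1,x)&=\hat w_{T_j}(t,x)\quad\text{for }x\in\operatorname{span}(e_1,\dots,e_j).
\end{aligned}
\end{equation}
If $w=\delta\beta$, then $\alpha_w=\beta$. So the \emph{reduced error} $\bar w=w-\delta\alpha_w$ vanishes exactly when $w$ is a coboundary. Note that the $j$-th component of $\alpha_w$ depends only on the $j$-th components of $w$.

A \emph{loop} is a string that takes $0$ to $0$. Its \emph{drift} is its first-order error at $0$. A \emph{relator} is a loop whose jet is the identity. Translating $x_1$ by $1$, folding, translating back and halving $x_1$ gives the loop
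$$
\varphi\colon x_1\mapsto x_1+x_1^2/2.
$$
By Lemma~\ref{span} there is a finite set $\mathcal J$ of rational jets such that the maps $u\mapsto\Phi^*u$, $\Phi\in\mathcal J$, span the space of linear maps from constant fields to $V$. By Lemma~\ref{jets} we can choose $\mathcal C$ so that these jets, their inverses and $\varphi^{-1}$ are jets of products of $\varphi$, $q^{\pm1}$ and rational linear gates. The missing shears between $Z_{k+2}$ and $Z_{k+4}$ are commutators of the others. The graph is now fixed.

\begin{lem}\label{rigid}
If the drift of a relator depends only on its length and starting time, then $w$ is a coboundary.
\end{lem}

\begin{proof}
Subtracting the coboundary of a field that depends only on $t$, we may assume that $w_{\id}(t,0)=0$. Then all relators have zero drift.

Consider a string of translations and identity gates that leads from $0$ to an integer point $x$ and ends at time $t$. Its error $\beta(t,x)$ does not depend on the string, since two such strings are completed to relators by the same return path. Summing along the coordinate axes shows that $\beta$ is a polynomial on the positive orthant. Subtracting its coboundary, we may assume that the translations and the identity have zero error.

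Now consider the loops of rational gates that visit only integer points and use the fold only where $x_1$ is a power of $2$. Their jets are products of $\varphi$, $q^{\pm1}$ and rational linear gates, so they form a group $G$. The drift $A(\Phi)$ of such a loop depends only on its jet $\Phi$. Indeed, two loops with the same jet can be prolonged by identity gates and then completed to relators by the same inverse loop. We have
$$
A(\Phi\Psi)=A(\Phi)+D\Phi(0)\,A(\Psi).
$$
Let $\Delta=2\id\in G$. Subtracting the coboundary of a constant field, we make $A(\Delta)=0$, so that $A(\Delta^{-1}\Phi\Delta)=A(\Phi)/2$.

On the jets tangent to the identity, $A$ is additive. If $\Phi-\id$ has order $j\ge2$, then $\Delta^{-1}\Phi\Delta$ and $\Phi^{2^{j-1}}$ agree to order $j$. Downward induction on $j$ gives $(2^{j-1}-\frac12)A(\Phi)=0$, so $A$ vanishes on these jets. For any $\Phi\in G$, the jets $\Delta^{-1}\Phi\Delta$ and $\Phi$ have the same linear part. Hence $A(\Phi)/2=A(\Phi)$, and $A=0$.

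Going from $0$ to $x$, applying a rational gate $g$, and returning to $0$, we see that $w_g(t,x)=0$ on a Zariski dense set. So $w_g=0$. Finally, let $g$ multiply a register by $2^{\pm1/2}$. The relator that applies $g$ twice, with a pause in between, and then undoes $g^2$ gives
$$
g\,w_g(t,x)+w_g(t',gx)=0\qquad\text{for all } t'>t.
$$
Thus $w_g$ does not depend on $t$, and a positive multiple of each of its coefficients vanishes.
\end{proof}

\subsection{Commands}

\begin{lem}\label{commands}
There are positive integers $N$ and $H$ with the following property. Let $g$ be one of the maps $\id$, $q$, $\varphi$, $x_i\pme x_j$, $x_i\pme\sqrt2\,x_j$. Then there is a loop of length $H$, ending with the identity gate, whose jet is $g^N$ and whose reduced first-order error vanishes in $V$ for every $w\in\LL$ and every starting time.
\end{lem}

These loops will be called \emph{commands}.

\begin{proof}
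Let $\WW$ be the space of $\F$-linear maps $\LL\to V$ that vanish on coboundaries, regarded as a vector space over $\Q$. The reduced error of a loop with invertible jet, pulled back to the beginning of the loop, is an element of $\WW$.

Take a relator $\omega$, a time $t$, and one of the jets $\Phi=\pm\Phi_0,\ \pm\sqrt2\,\Phi_0$ with $\Phi_0\in\mathcal J$. Consider the loop that executes, in this order,
$$
\Phi,\quad \Delta^{-j},\quad \omega,\quad \Delta^{j},\quad \Phi^{-1},\quad g,
$$
with $\omega$ starting at time $t$. Pad it at both ends with identity gates, so that the finitely many loops to be used occupy a common time interval of length $h=O(j)$. Its jet is $g$.

An error made while the contraction is $2^{-i}$ is evaluated at $2^{-i}\xi$ and multiplied by $2^i$. Hence the reduced error of the loop, divided by $2^j$, converges to
$$
\Phi^*\bigl(u+\operatorname{drift}\omega\bigr).
$$
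Here $u$ is the sum of two convergent series, which come from $\Delta^{\mp j}$ and depend only on $t$ and the length of $\omega$. The convergence holds under both real embeddings of $\F$, that is, in $\WW\otimes\R$.

The set of limits is symmetric about $0$. Its differences include $\Phi^*(\operatorname{drift}\omega-\operatorname{drift}\omega')$ for relators of equal length and starting time. By Lemma~\ref{rigid} and the choice of $\mathcal J$, the limits span $\WW\otimes\R$. So for large $j$ the origin is interior to the convex hull of the reduced errors $E_i\in\WW$ of finitely many of our loops. Therefore $\sum p_iE_i=0$ for some non-negative integers $p_i$ with positive sum $p$. We can use the same $h$ and $p$ for all $g$.

Concatenate $N=p^s$ of these loops. If the one in place $l$ has index $i(l)$, the total reduced error is $\sum_lU^lE_{i(l)}$, where $U$ is the pull-back by $g$ combined with the time shift by $h$. The operator $U$ is unipotent, so $U^l$ is a polynomial in $l$, of degree less than $s$ if $s$ is large. By Prouhet's identity, the $p$ classes of integers $0\le l<p^s$, sorted by the sum of their base $p$ digits mod $p$, have equal power sums in all degrees less than $s$. Give the index $i$ to $p_i$ of the classes. Then the total is a fixed operator applied to $\sum p_iE_i$, so it is zero. Put $H=Nh$.
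\end{proof}

\subsection{Corrections}
Once changes of variable can be made without error, any error can be corrected by measuring it.

\begin{lem}\label{correct}
Let $\PP$ be a finite-dimensional space over $\F$, and let $E_1,E_2,\dots$ be linear maps $\PP\to V$, with values $u_i=E_i(\cdot)(0)$ at the origin. Suppose that every tail of the sequence $(u_i)$ spans the same space, and that this space separates the points of $\PP$. Then every linear map $G\colon\PP\to V$ is a finite sum $\sum\Phi_i^*E_i$, with distinct indices $i$ and with jets $\Phi_i$ over $\F$ such that $\det D\Phi_i(0)=1$.
\end{lem}

\begin{proof}
Choose disjoint finite sets of indices, on each of which the $u_i$ span that space. Take one set $I_{jl}$ for each pair of registers, and one set $I_A$ for each $A$ in a finite subset of $\SL(\Q)$ that spans all matrices.

For $i\in I_{jl}$, let $\Phi_i^{-1}$ be obtained by adding a number $c_i$ to the $(j,l)$ entry of a fixed matrix in $\SL(\Q)$ whose $(j,l)$ cofactor is zero. For $i\in I_A$, let $\Phi_i=A^{-1}\circ(\id+H_i)$, where $H_i$ has order at least two.

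The numbers $c_i$ change the value of the sum at the origin by $\sum c_i(u_i)_l\,e_j$. The components $(u_i)_l$ span the dual of $\PP$, so this value can be made equal to that of $G$. The part of $H_i$ of degree $s+1$ does not affect the terms of degree less than $s$. It changes those of degree $s$ by $-DH_i\cdot Au_i$. These expressions span all the maps $(u_i)_l\,\partial_jH$, hence all linear maps from $\PP$ to homogeneous fields of degree $s$. So we can match $G$ one degree at a time.
\end{proof}

\section{Routines}\label{routines}

Here the previous lemmas are turned into pieces of a program which perform the basic operations on the deviation with negligible error.

\subsection{Flowcharts}
The \emph{flowchart} of type $k$ will be a finite directed subgraph of the lattice $H\Z^3$ in the space of positions $S$. Each of its segments carries a tick, which is repeated $H$ times, and $H$ gates, one after each tick. The last gate is the identity. So a segment changes at most one counter, by $\pm H$, and we measure the counters in units of $H$. A segment is a command, unless it is part of one of the \emph{raw} strings introduced below. At certain nodes a handover passes control to the flowchart of a neighboring type.

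A node with two outgoing segments usually has a \emph{test} of the form ``this counter equals that constant''. One of the two segments, the \emph{exit}, is taken exactly when the test holds. The instruction ``repeat $c$ times'' is realized by increasing a free counter after each repetition until it equals $c$, and then decreasing it until it equals $0$.

The raw strings all use the tick $S_1\pe1$ and lie, far apart, on lines in the plane $S_3=0$. They are padded with identity gates to a multiple of $H$. All other connections are routed disjointly through the third dimension, using as many identity commands as necessary.

Suppose that the error of each edge is a polynomial of degree at most $d$, with one polynomial for each outcome in the case of a table edge. A letter always follows the same path in the graph, so its first-order error is a polynomial of degree at most $d+1$. While one tick is repeated, the public part of the error of a step (tick, gate) is an element of $\LL$. The private deviation and the initial values of the private registers enter as parameters.

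The error of the tick drops out of $\hat w_g$. So (\ref{alpha}) defines one polynomial field $\alpha^k$ on $\R^m$, with public components only, that serves for all ticks of type $k$. We reduce the error of every step, including those with the gates $\theta^\pm$, by subtracting $\delta\alpha^k$. The reduced error of a handover from $k$ to $k'$ is its error plus $\alpha^k-\alpha^{k'}$. Then, along any path with composition $\bar f$,
\begin{equation}\label{telescope}
\text{first-order error}=\text{reduced first-order error}+\alpha^{\rm end}\circ\bar f-D\bar f\cdot\alpha^{\rm start}.
\end{equation}

Let $\bc_k$ be the $x_1$-component, at the public point $0$, of the reduced error of the raw segment whose first gate is $\theta^+$ and whose other gates are the identity. It is a polynomial in the private registers.

\subsection{The basic routines}

\begin{defn}
A \emph{routine} for a map $h$ is a piece of flowchart with one entrance and one exit, which restores the counters and has public coarse point $0$ at both ends. As long as the deviations are at most $\eta$, we require the following.
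\begin{enumerate}[(i)]
\item The maps $\bar f_e$ act on the deviation as $h$, up to a negligible error.
\item For polynomial errors of norm at most $1$, the public part of the reduced first-order error is negligible.
\item There are $O(n)$ steps. The deviation stays below $C\nu(|\xi|+\si)$, where $\xi$ is its initial value, and the derivative between any two steps is at most $C\nu^2$.
\end{enumerate}
\end{defn}

A command is a routine. The errors in the private registers are not corrected.

\begin{lem}\label{basic}
For each type $k$ there are routines for:
\begin{enumerate}[\rm(1)]
\item any given jet $\Phi$ over $\F$ with $\det D\Phi(0)=1$;
\item the linear gates, $q^{\pm1}$, and the fold;
\item the translation $x_1\pe\si$, except that in {\rm(ii)} an error $ce_1$ remains, where $c$ is the value of $\bc_k$ at a fixed position and at the current counters and private deviation;
\item the identity, with control passing from $k$ to $k'=k\pm1$, except that {\rm(ii)} holds only outside $Z_k\times Z_{k'}$. In these two blocks, the errors that remain come from the private errors and from the reduced errors of the handover letters.
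\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{jets}, applied with $\psi=\varphi^N$, it is enough to treat a shear $x_i\pe cx_j$ with $c\in\F$. The commands give these shears for $c\in N\Z[\sqrt2]$. Let $\lambda>1$ be a power of the unit $1+\sqrt2$ that is congruent to $1$ modulo a sufficiently divisible integer. Write $\lambda=1+Nb$. Then
$$
\begin{pmatrix}1&N\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\b&1\end{pmatrix}
\begin{pmatrix}1&-N/\lambda\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-b\lambda&1\end{pmatrix}
=\begin{pmatrix}\lambda&0\\0&1/\lambda\end{pmatrix}
$$
is a product of commands. Choose $n'$ so that $\nu'=\lambda^{n'}\in(\nu/\lambda,\nu]$.

Repeat $n'$ times: divide $x_j$ by $\lambda$, multiply a third register by $\lambda$, and apply $x_i\pe c(\lambda-1)x_j$. Then undo the scalings. The result is the shear with coefficient $c(1-1/\nu')$. Conjugating a command by the same scalings gives the coefficient $N/\nu'$. Commutators of shears multiply their coefficients. Starting from $cN^{-s}$ in place of $c$, we therefore obtain $c(1-1/\nu')\nu'^{-s}$ for $0\le s<J$. The sum of these coefficients is $c(1-\nu'^{-J})$, as required.

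We call these routines \emph{frames}. They contain no raw strings. So the raw strings of the whole flowchart can be laid out first, and one $\lambda$ can then be chosen for all the frames.

\smallskip
(2) Put the gate on a line as a raw string. On the same line, before it, put raw relators at widely separated times. Their reduced errors are linear maps $E_i$ from $\PP=\LL/\text{coboundaries}$ to $V$. The drift of a relator is polynomial in the starting time. By Lemma~\ref{rigid} the drifts separate the points of $\PP$, and padding does not change this, since the identity string is itself a relator. So the relators can be chosen to satisfy the hypothesis of Lemma~\ref{correct}. Enclose the $i$-th one between the frames $\Phi_i$ and $\Phi_i^{-1}$, which are detours from the line. In this way we can insert any linear function of $w\in\PP$ as an error before the gate, or likewise after it.

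For an invertible gate we insert minus the pull-back of its reduced error. For the fold, write the first component of the reduced error as $\xi_1A+B$, with $B$ independent of $\xi_1$. Insert $-\frac12Ae_1$ before the fold, and insert $-Be_1$ after it. The other components are cancelled before it.

The same argument corrects a string of translations from $0$ to any integer point, or from there back to $0$.

\smallskip
(3) By the last remark we can, with negligible error, go to any public integer point $x$, execute there a raw segment containing $\theta^+$ or $\theta^-$ at the position $(0,Hj,0)$, and return to $0$. Each use takes a new value of $j$. Write the reduced error of the segment as $P^+(j,\cdot)$, a function of its initial point, or as $P^-(j,\cdot)$, a function of its final point. These are polynomials of bounded degree.

Let $I$ be either the identity or the change of sign of all public registers except $x_1$. The sequence $\theta^+,I,\theta^-,I$ acts as the identity, with error
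$$
P^+(j,x+\xi)+I\,P^-(j',x'+I\xi).
$$
The values of these expressions at $\xi=0$ all vanish only if $(P^+,P^-)=(ce_1,-ce_1)$ with $c$ constant. Apply Lemma~\ref{correct} to the space of pairs modulo this line. It cancels the error of one further segment $\theta^+$ at $x=0$, apart from the constant term of its first component.

\smallskip
(4) The type $k$ translates the position of $Z_{k'}$ to a new point $(0,Hj',0)$, and the registers outside $Z_k\times Z_{k'}$ to an integer point $x$. It arrives at its own new position $(0,Hj,0)$ and hands over. The type $k'$ then translates the position of $Z_k$ and the point $x$ back to $0$. Both paths are corrected as in (2). Outside $Z_k\times Z_{k'}$ there remains a polynomial error $P(j,j',x+\xi)$. The opposite handover has an error $P'$ of the same kind.

Consider round trips, with or without a change of sign of all these registers at each end. Their errors at $\xi=0$ separate the pairs $(P,P')$. So Lemma~\ref{correct}, with frames that act only outside $Z_k\times Z_{k'}$, cancels the error of one further handover at $x=0$.
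\end{proof}

Conjugating by linear routines, we can apply (2) and (3) to any public registers, and change the sign of the translation.

\section{The renormalization words}\label{words}

We now write the program. To each edge $e$ it assigns a path $W_e$ in the graph, along which the system applies $f_e$ to the rescaled deviation $X=\xi/\si$.

\subsection{Circuits}
An \emph{elementary operation} on $X$ is a linear gate or one of the maps $X_i\pme X_jX_l$, $X_i\mapsto X_i^2$, $X_i\pme1$, on any registers. A type for which these registers are public can perform it with routines. For the product, multiply $\xi_i$ by $\si$, apply the quadratic shear, and divide by $\si$. For the square, fold and divide by $\si$. The scalings are repetitions of the gates $2^{\pm1}$. A \emph{circuit} is a sequence of elementary operations.

Fix three registers $A_1,A_2,A_3$, the \emph{accumulators}, and write $\E_{ij}(P)$ for $A_i\pe PA_j$. Here $P$ is a polynomial in other registers, the \emph{inputs}. Following \cite{BC}, we use the identities
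\begin{equation}\label{BOC}
\E_{ij}(P+Q)=\E_{ij}(P)\E_{ij}(Q),\qquad \E_{ij}(PQ)=[\E_{il}(P),\E_{lj}(Q)].
\end{equation}
They turn a formula for $P$ into a circuit for $\E_{ij}(P)$. The leaves of the formula may be inputs, $\pm1$, $\sqrt2$, an integer (by repetition), or a power of $2$ (by first contracting one accumulator). The sequence
\begin{equation}\label{add}
\E_{12}(-P),\qquad A_2\pe1,\qquad \E_{12}(P),\qquad A_2\me1
\end{equation}
performs $A_1\pe P$ and restores the other accumulators, whatever their values.

We need one more kind of leaf, a detector of zero. Let $\mathbf M=\E_{12}(1)\E_{21}(P)$. The $(1,2)$ entry of $\mathbf M^s$ is $U_{s-1}(1+P/2)$, where $U_s$ is the Chebyshev polynomial of the second kind. Conjugating $\E_{23}(1)$ by $\mathbf M^s$, and dividing the result by its conjugate under $A_1\mapsto-A_1$, gives $\E_{13}(2U_{s-1}(1+P/2))$. So
$$
Q(\zeta)=n^{-3}\,U_{n^3-1}\Bigl(1-\frac{\zeta^2}{2n^3}\Bigr)\qquad\text{and}\qquad
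\chi(\zeta)=\frac{3}{2\nu}\,U_{n-1}\Bigl(\frac54\,Q(\zeta)\Bigr)
$$
have circuits of a fixed form, made of nested instructions ``repeat $n$ times'' and ``repeat $\ell$ times''.

Recall that $U_{s-1}(\cos\vartheta)=\sin s\vartheta/\sin\vartheta$. It follows that $Q(0)=1$, and that $|Q(\zeta)|\le2n^{-3/2}$ for $1\le|\zeta|\le Cn$. Also $U_{n-1}(5/4)=\frac23(\nu-\nu^{-1})$. Hence, for an integer $|\zeta_0|\le Cn$ and complex $\zeta$ with $|\zeta-\zeta_0|\le2\eta$,
\begin{equation}\label{chi}
\chi(\zeta)=\mathbf 1_{\{\zeta_0=0\}}+O\bigl(\nu^{o(1)}|\zeta-\zeta_0|+\nu^{-1}\bigr),
\end{equation}
and all the matrix powers involved are at most $\nu^{1+o(1)}$. To use $\chi(\zeta-c)$ as a leaf, we translate the input by $-c$ and afterwards translate it back. Finally, the polynomial
$$
\rd(u)=1-(1-u^{10K})^{10K}
$$
fixes $0$ and $1$ and is flat to order $10K$ at both points.

\subsection{The circuit of an edge}\label{edgecircuit}
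The circuit of $\theta^\pm$ is the commutator of $x_1\pe\si x_3$ with a unit translation of $x_3$, where the shear is performed by contracting $x_3$. The circuits of the other gates, of the ticks, of $\iota$ and of $a_5\pe i$ are the evident ones.

A guard edge uses (\ref{add}), with its alarm and $S_1,S_2$ as accumulators. A table edge uses (\ref{add}) with the accumulators $a_1,a_2,a_3$. For a table edge, each factor $\E_{12}(\pm P)$ is enclosed in a \emph{bracket}: the whole vector $a$ is multiplied by $\kappa$ before it and by $\kappa^{-1}$ after it.

The circuits of guard edges and of checking tables begin with a \emph{size test}. Let $j$ be the number of factors $\E(\text{leaf})$ in the rest of the circuit. For each input $\zeta$, put $U=\E_{12}(\zeta)\E_{21}(\zeta)$. For $s=1,\dots,j$, perform
$$
U^s\ \text{ followed by }\ U^{-s},\qquad A_1\pe1,\qquad U^s\ \text{ followed by }\ U^{-s},\qquad A_1\me1.
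$$
If the table contains the term $\zeta_L$ defined below, do the same afterwards with $\zeta=\zeta_L$. For tables, each pair $U^s,U^{-s}$ is enclosed in a bracket. The size test is the identity map; it will be used only in \S\ref{descent}.

\subsection{The flowchart}
To each sheet $Q$ of type $k$ we assign a node of the flowchart of type $k+3$, the \emph{cut} of $Q$. Let $p_Q$ be the coarse point at which $Z_{k+3}$ has this position and all other registers vanish. Every cut has one incoming and one outgoing identity command, shared by all paths through it. For an edge $e$ from $Q$ to $Q'$, the \emph{word} $W_e$ leads from the cut of $Q$ to the cut of $Q'$ as follows.

\smallskip
\emph{Reading.} Suppose that $Q$ is a branch with bit $\beta(X)$. The type $k+3$ multiplies its public register $x_2$ by $\si/\tau$. It adds $\rd(\beta(X))$ to it by (\ref{add}), with the accumulators $x_2,x_1,x_3\in Z_{k+4}$, and then multiplies it by $\tau/\si$. The deviation of $x_2$ has now gained the \emph{signal} $\tau\rd(\beta(X))$. The path arrives at a \emph{read node}, with two outgoing segments. They belong to the two edges leaving $Q$, and their ticks $L_0,L_1$ are the same at all read nodes. On each side the signal is removed by the inverse circuit.

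\smallskip
\emph{Execution.} If $e$ is the last edge of a handover letter, control passes from $k+3$ to $k+3\pm1$ by Lemma~\ref{basic}(4), and the word ends. Otherwise the circuit of $e$ involves at most one of the blocks $Z_{k+2},Z_{k+4}$. Control passes to the type $k+2$, or to $k+4$ if $Z_{k+2}$ is involved. That type executes the circuit and returns control to $k+3$.

\smallskip
The circuit is not written in the flowchart. It is stored as an integer $\Pi_e$ and is run by an interpreter. A \emph{macro} is either an elementary operation repeated $c$ times, where $c$ is one of the symbols $1,n,\ell,n',\Pi_{e'}$, or the circuit of $\E_{ij}(\pm\chi(\zeta))$ for a register $\zeta$. Number the macros available to the given type $1,\dots,b$. The interpreter uses three counters $A,B,B'$.
\begin{enumerate}[(1)]
\item Increase $A$ until $A=\Pi_e$.
\item If $A=0$, decrease $B'$ until $B'=0$, and finish. Otherwise increase $B'$ by $1$.
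\item Go around a cycle of nodes $1,\dots,b$, decreasing $A$ before each node and increasing $B$ after each full turn, until $A=0$ at some node $i$.
\item Until $B=0$, decrease $B$ and increase $A$. Execute the macro $i$ and return to (2).
\end{enumerate}
Thus the digits of $\Pi_e$, written in base $b$ with digits $1,\dots,b$, form the list of macros executed. The macros need at most six further counters. Each word has its own copies of the interpreter and of the routines.

There is one more path, the \emph{initial word}. It starts on the sheet $o_0$ at the coarse point $0$, and nothing leads into it. It multiplies all public deviations by $\si^2$, passes control to the type $1$, and multiplies the deviations in $Z_0$ by $\si^2$. It then passes control to the types $2$ and $3$, and ends at the cut of $o_0$.

The flowchart is now fixed, apart from the numerical values of $n,\ell,n',\Pi_e$ in its tests. A word has $\nu^{o(1)}$ steps, and its coarse points are $O(n)$.

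\begin{lem}\label{runs}
Consider a path in the flowchart that starts with zero counters, takes an exit only when its test holds, but is allowed to ignore exits. If it leaves every repetition it enters, then it ignores no exit.
\end{lem}

\begin{proof}
Except in step (2) of the interpreter, the tested counter is strictly monotone during the repetition, so the test holds at most once. If the exit $A=0$ in step (2) is ignored, then $A$ becomes negative and step (3) never ends.
\end{proof}

\subsection{The tables}
Let $L$ be a letter. Each position at which the flowchart can prescribe $L$ gives one \emph{rule}. The rule consists of this position, the public coarse point at that moment, and the test if $L$ is the first tick of an exit. For a public block $Z_l$, the rule defines an affine subspace $\Sigma$ in the space of the private position, the private counters and $Z_l$. The \emph{checking} polynomial for $L$ and $Z_l$ is
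\begin{equation}\label{check}
P=\nu\Bigl(C\prod_{\text{rules}}\dist(\cdot,\Sigma)^K+\zeta_L^K\Bigr).
\end{equation}
Different rules have different integer positions. So we can choose the integer $C$ to clear the denominators and to ensure that $P\ge\nu\min\dist(\cdot,\Sigma)^K$. The term $\zeta_L$ is present only for $L=L_i$ and $l=k+1$, where
$$
\zeta_{L_i}=(x_2/\tau-i)\prod_s|S-s|^{10K}.
$$
Here $s$ runs over the integer points of the flowchart that are not read nodes.

For an integer point $s$ of the flowchart, put $\chi_s=\prod_j\chi(S_j-s_j)$, and let
$$
\tilde x=\rd\Bigl(\sum_{\text{read nodes}}\chi_s\Bigr)\,x_2/\tau .
$$
The next letter is determined by the position, together with the result of a test or the value of the signal. So for each vertex of a selecting tree we can choose functions $\beta_s$ that give the correct outcome at the position $s$. Each $\beta_s$ is $0$, $1$, $\chi(\zeta-c)$, $1-\chi(\zeta-c)$, $\tilde x$ or $1-\tilde x$, where $\zeta=c$ is the test at $s$, and the last two occur only in the tree at $o_k$. The \emph{selecting} polynomial is
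$$
P=\rd\Bigl(\sum_s\chi_s\beta_s\Bigr).
$$

The circuit of every edge is now a finite list of macros. The list refers to $n,\ell,n',\Pi_{e'}$ only as symbols, and does not depend on their values. \emph{We define $\Pi_e$ to be the integer that encodes this list.} This closes the self-reference, and $\Pi_e$ does not depend on $n$.

\subsection{Domains}
Let $\DD_e$ be the union of the closed $\eta$-balls about the coarse points at which $e$ occurs in some word, including the initial one. During the letter $L_i$ that leaves a read node, the ball is intersected with the slab
\begin{equation}\label{slab}
|x_2-\tau i|\le\tau\eta.
\end{equation}
So $\DD_e$ is a finite union of disjoint convex sets. By (\ref{chi}), a selecting polynomial is close to the correct outcome on each of them.

At any moment, the matrix accumulated by a circuit (\ref{BOC}) is a product of completed factors and the unfinished part of one leaf. There are at most three completed factors for each vertex on the current branch of the formula. On $\DD_e$, all subformulas are $\nu^{o(1)}$, apart from those with the explicit factors $\nu$ and $1/\tau$, and each of these factors is met once along a branch. The unfinished part of a leaf is at most $\nu^{4}$. Hence these matrices, their inverses and all intermediate values are bounded by $\nu^{c_0}$, where $c_0$ \emph{does not depend on $K$ or on the size of the formula}. This is our choice of $c_0$.

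For $X\in\DD_e$, the \emph{reference orbit} is the orbit of $p_Q+\si X$ under the maps $\bar f$ along $W_e$. For the initial word we take the orbits of the ball $|x|\le\nu^{-7}$. Let $\DD'$ be the $\rho$-neighborhood, edge by edge, of all the reference orbits and of the points $p_Q$.

\begin{lem}\label{reference}
The following holds for $X\in\DD_e$, and for complex $X$ within $2\rho$ of $\DD_e$.
\begin{enumerate}[\rm(1)]
\item The reference orbit stays within $\nu^{-1}$ of the coarse points. At each time, its points for different $X$ form a set of diameter at most $\rho/\nu$.
\item It ends at $p_{Q'}+\si f_e(X)$, up to a negligible error. Its derivative between any two times is at most $\Gamma$.
\item $\DD'$ lies in the interior of $\DD$, and $f_e-\bar f_e$ is negligible on the complex $\rho$-neighborhood of $\DD'_e$.
\end{enumerate}
\end{lem}

\begin{proof}
Between routines, and apart from the signal, the deviation is at most $\si\nu^{c_0}=\nu^{-8}$. The signal is $\tau i+O(\tau\eta^{10K})$, and $\eta^{10K}=\nu^{-10/3}$. Inside a routine these quantities grow at most by a factor $C\nu$. This gives (1). Part (2) follows from the definition of a routine and the bounds on the circuits, since there are only $\nu^{o(1)}$ routines.

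Near $\DD'$, the private deviations are $O(\rho)$ and the public ones are $O(\nu^{-1})$. At a read node, $x_2/\tau=i+O(\nu^{-1})$. So the increments (\ref{guard}) and (\ref{check}) are at most $\nu^{1-K+o(1)}$. By (\ref{chi}), a selecting polynomial differs from its outcome by even less. This gives (3).
\end{proof}

\section{Contraction of the renormalization operator}\label{contraction}

In this section we define the renormalization and find a neighborhood of the degenerate system $(f_e,0)$ that it maps into itself. The errors pass through a short chain of subspaces and then disappear.

\subsection{Spaces of errors}
For functions on $\DD'_e\times\{|y|\le\rho\}$ we use the norm
$$
\|v\|=\max_{j\le r}\ \rho^j\sup|D^jv|.
$$
Consider the following sets of errors, all but the first being functions of $x$ with values in $\R^m$.
\begin{itemize}
\item[$\BB_0$:] All errors $(v,w)$ of norm at most $1$.
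\item[$\BB_*$:] Errors of norm at most $1$ that are supported on the table edges, have only $a$-components, and do not depend on $a$.
\item[$\BB_1$:] Sums of a polynomial error of degree at most $d$ and an arbitrary error with only private components, both of norm at most $1$. A table edge has one polynomial for each outcome.
\item[$\BB_2$:] Elements of $\BB_1$ for which all the polynomials $\bc_k$ are constant.
\item[$\BB_3$:] Elements of $\BB_1$ for which all the $\bc_k$ vanish.
\item[$\BB_4$:] Polynomial elements of $\BB_1$ which on each edge of type $k$ have the form $D\bar f_e\cdot A+B$, where $A$ and $B$ take values in $Z_{k+2}\times Z_{k+3}\times Z_{k+4}$.
\end{itemize}
The edges that enter into $\alpha^k$ and $\bc_k$ have diagonal derivatives. So for an error in $\BB_4$, the field $\alpha^k$ takes values in $Z_{k+2}\times Z_{k+3}\times Z_{k+4}$, and $\bc_k=0$. Thus $\BB_4\subset\BB_3\subset\BB_2\subset\BB_1$. Put
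$$
\VV=\eps\Bigl(\BB_0+\frac M\kappa\,\BB_*+\sum_{j=1}^4M^j\BB_j\Bigr).
$$
Let $\UU$ be the set of systems such that
$$
F-(\bar f,0)\in\VV\ \text{ on }\DD'\times\{|y|\le\rho\},\qquad |F-(f,0)|\le\sqrt\eps\ \text{ on the whole domain}.
$$
By Lemma~\ref{reference}(3), $\UU$ contains a $C^r$-neighborhood of $(f,0)$.

\subsection{The renormalization}
For $F\in\UU$, fix a decomposition of its error as in $\VV$. Let $Q$ be a sheet of type $k$, and let $\alpha=\alpha^{k+3}$ be computed from the polynomial parts. All words leaving the cut of $Q$ begin with the same edge, and all words arriving there end with the same edge. For both edges $\bar f=\id$. Let $v^+$ and $w^-$ be the Taylor polynomials of degree $r-1$, at $(p_Q,0)$, of the $\BB_0$-parts of $v$ on the former and of $w$ on the latter. Define the chart
$$
\Psi_Q(X,Y)=\bigl(x+\alpha(x)-v^+(x,\si Y)+v^+(x,0),\ \ \si Y+w^-(x,0)\bigr),\qquad x=p_Q+\si X .
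$$

\begin{defn}
The \emph{renormalization} of $F$ is the system
$$
(RF)_e=\Psi_{Q'}^{-1}\circ F^{W_e}\circ\Psi_Q,
$$
where $F^{W_e}$ is the composition along the word of the edge $e\colon Q\to Q'$.
\end{defn}

Let $T$ denote the first-order error of $RF$, computed along the reference orbits and restricted to $\DD'$. It is linear in the summands of the error of $F$.

\begin{lem}\label{linear}
With $\BB_5=\{0\}$, we have
$$
T\BB_*=0,\qquad T\BB_0\subset M\BB_1+\frac M\kappa\BB_*+M\kappa\BB_0,\qquad T\BB_j\subset M\BB_{j+1}+M\kappa\BB_0\quad(1\le j\le4).
$$
\end{lem}

\begin{proof}
\emph{The class $\BB_*$.} The two passages through a table edge differ only in $a$. So the same error is added twice, and $\iota$ reverses its sign in between.

\smallskip
\emph{The variable $y$.} To first order, $y$ affects only the first edge of a word, and $w$ matters only on the last edge. Both effects are removed by the chart, up to negligible Taylor remainders. From now on the errors depend only on $x$.

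\smallskip
\emph{The error of one routine.} Replace the error at each step by its Taylor polynomial of degree $r-1$ at a point of the reference orbit. By Lemma~\ref{reference}(1), the change is negligible. The first-order error of a routine is then a holomorphic function $E(\xi)$ of the entering deviation. It is bounded by $\nu^3$ on a ball of radius $\rho/\nu^2$. For $X\in\DD'_e$, the signal may be replaced by the constant $\tau i$, and $\xi$ then varies by $O(\nu^{-8})$. So $E$ may in turn be replaced by a polynomial of degree $r-1$. It is carried to the end of the word by the derivative of the remaining circuit. Apart from the factor $\kappa^{-1}$ of a bracket, this costs a fixed power of $\nu$, which determines $M$.

\smallskip
\emph{Edges other than tables.} The intermediate values and the derivatives of the circuit are polynomials in $X$, whose degrees are bounded in terms of $K$. The same holds for the reading, and the bound $\nu^{c_0}$ holds for these circuits on the whole polydisk of radius $n^2$. So the total error is a polynomial of norm at most $M$, whose degree is bounded in terms of $r$ and $K$. This bound determines $d$.

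\smallskip
\emph{Table edges.} On $\DD'_e$ the polynomial $P$ equals its outcome up to a negligible term. So outside the brackets the state is an affine function of $X$, and a complete bracket has constant derivative, up to negligible terms. The errors made there are polynomials as before, one for each outcome.

Inside a bracket, each register outside $a$ equals its initial value plus a constant. Let $\xi^0$ be $\xi$ with the $a$-components set to zero. Then $E(\xi)-E(\xi^0)$ is proportional to the current scale of $a$, which is $\kappa$ while the formula is evaluated. Therefore the components outside $a$ contribute a polynomial plus a term of norm at most $M\kappa$. While $a$ is only being rescaled, they contribute a polynomial.

The $a$-components of $E(\xi^0)$ are divided by the current scale and multiplied by matrices that depend only on the inputs. They give an element of $(M/\kappa)\BB_*$. The $a$-components of $E(\xi)-E(\xi^0)$ are not amplified by $\kappa^{-1}$. Neither is the effect on $a$ of an error in an input. These two give private errors, of norm at most $M$ by the Cauchy estimates. This proves the assertion about $\BB_0$.

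\smallskip
\emph{The class $\BB_1$.} The chart removes the boundary terms in (\ref{telescope}). By Lemma~\ref{basic}, only two kinds of errors are then left.

The first kind lies in the blocks that have control during the word. For an edge of type $k$, these are among $Z_{k+2},Z_{k+3},Z_{k+4}$. Such an error is made before the circuit, after the circuit, or in a block that the circuit does not involve. By the preceding analysis, these errors add up to an element of $M\BB_4+M\kappa\BB_0$.

If the given error is in $\BB_4$, there are no errors of the first kind. Indeed, there are no private errors. For a handover between $l$ and $l\pm1$, neither the error of the letter nor the fields $\alpha^l$ and $\alpha^{l\pm1}$ have components in $Z_l\times Z_{l\pm1}$.

The second kind is the error $c/\si$, from Lemma~\ref{basic}(3), in each unit translation of a circuit. No accumulator is translated inside a bracket. So these errors add up to an element of $M\BB_1+M\kappa\BB_0$, and they vanish if all the $\bc_l$ do. This proves the assertions about $\BB_3$ and $\BB_4$.

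It remains to compute $\bc_k$ for the new error. Only the $x_1$-components matter, with $x_1\in Z_{k+1}$. Among the edges that enter into $\bc_k$, only two have such a component: the gates $x_1\pe1$ and $\theta^+$. Both are executed by the type $k+2$, so their errors depend only on the registers of $Z_{k+2}$. Hence the new $\bc_k$ does not depend on $Z_k$, that is, it is constant. This proves the assertion about $\BB_1$.

If the old $\bc_{k+2}$ is a constant $c$, the $x_1$-errors of these two gates are $c/\si$ and $c$. By (\ref{alpha}), the $x_1$-component of the new $\alpha^k$ is $(c/\si)x_1$. So the reduced error of $\theta^+$ is $c-(c/\si)\si=0$, and the new $\bc_k$ vanishes. This proves the assertion about $\BB_2$.
\end{proof}

\begin{thm}\label{renorm}
$R\,\UU\subset\UU$. For $X\in\DD_e$ and $|Y|\le1$, the $F$-orbit of $\Psi_Q(X,Y)$ follows $W_e$ and stays in $\DD'\times\{|y|\le\rho\}$ until the next cut.
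\end{thm}

\begin{proof}
Let $v$ be the error of $F$, so that $\|v\|\le\Gamma^{O(1)}\eps$. Let $\delta_t$ be the difference between the true orbit and the reference orbit $\bar x_t$, as a function of $(X,Y)$. Split $v$ at each step into its Taylor polynomial and the remainder.

By Lemma~\ref{reference} and the Cauchy estimates, $\bar x_t$ is within $C\rho/\nu$ of a constant in the norm $\|\cdot\|$. As long as $\|\delta_t\|\le\rho/\nu$, the remainder composed with either orbit has norm at most $C\nu^{-r}\|v\|$. Since the maps $\bar f$ are at most quadratic,
$$
\delta_{t+1}=D\bar f(\bar x_t)\,\delta_t+v(\bar x_t)+O\bigl(\|\delta_t\|^2+\|v\|\,\|\delta_t\|/\rho+\nu^{-r}\|v\|\bigr).
$$
By Lemma~\ref{reference}(2) and induction on $t$, we get $\|\delta_t\|\le\Gamma^{O(1)}\eps$. The same induction in the $C^0$ norm works for all $X\in\DD_e$ and $|Y|\le1$. It proves the second assertion, and it gives $|RF-(f,0)|\le\Gamma^{O(1)}\eps\le\sqrt\eps$.

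The charts differ from affine ones by polynomial terms that are linear in $v$. Summing the recursion, and using Lemma~\ref{reference}(3), we obtain on $\DD'$
$$
\|RF-(\bar f,0)-Tv\|\le\Gamma^{O(1)}\eps^2<\eps/2 .
$$
By Lemma~\ref{linear}, $Tv$ lies in the set obtained from $\VV$ by replacing $\BB_0$ with $5M^5\kappa\,\BB_0$. Since $5M^5\kappa<1/2$, the theorem follows.
\end{proof}

\section{Non-existence of periodic orbits}\label{descent}

Theorem~\ref{renorm} lifts the orbits of $RF$ to orbits of $F$. We now prove the converse for complete orbits. The difficulty is that the rescaled deviation may a priori be as large as $1/\si$.

\begin{prop}\label{down}
Let $F\in\UU$. Every orbit of $F$ that is defined for all times follows a sequence of words. Its points at the cuts, read in the charts $\Psi_Q$, form an orbit of $RF$.
\end{prop}

\begin{proof}
Distinct coarse points are at a distance much larger than $\eta$. Guards and checking tables change only registers whose coarse values on the next edge are prescribed. So the coarse points of the orbit follow the flowchart, and hence a sequence of words $W_{e_j}$. The initial word does not occur, since nothing leads into it.

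The edges $e_j$ form a path in the graph. Let $X_j$ be the rescaled deviations at the cuts, so $|X_j|\le1/\si$. We must show that $X_j\in\DD_{e_j}$, with some margin. Call a quantity \emph{tiny} if it is at most $\Gamma^{O(1)}\sqrt\eps$, and put $\eta'=\nu^{-1/(2K)}\ll\eta$.

\smallskip
\emph{Step 1: the routines.} All deviations along the orbit are at most $\eta$. In a gadget, the two additions of $P$ cancel up to a tiny error, whatever the value of $P$. The guards change only the private alarms, and they increase them. So each routine acts on the deviation as prescribed, up to a tiny error, except that the alarms of the blocks in control may increase.

Let $e$ have type $k$. During $W_e$, control belongs to the types $k+2,k+3,k+4$, and the reading changes only $Z_{k+4}$. So, up to tiny errors, the blocks $Z_{k-1},Z_k,Z_{k+1}$ are changed only by the circuit of $e$. If $e$ is a selecting table, this circuit changes only $a$.

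\smallskip
\emph{Step 2: guards and checks are computed correctly.} All values in such a circuit are bounded by $\Gamma$, so each operation is performed with a tiny additive error. These errors are multiplied by the later matrices, which have high degree in the inputs. The size test bounds them, as follows.

The matrices $U^{\pm s}$ have norm at most $C(1+\zeta^2)^s$, and the $(1,1)$ entry of $U^s$ is at least $(1+\zeta^2)^s$. Suppose that $(1+\zeta^2)^{s-1}\le3\Gamma$, which is true for $s=1$. Then $(1+\zeta^2)^s\le\Gamma^{O(1)}$, so the $s$-th stage is performed with a tiny error. Its two vectors differ by $U^se_1$ halfway through, and both are bounded by $\Gamma$. Hence $(1+\zeta^2)^s\le3\Gamma$.

By induction, $(1+\zeta^2)^j\le3\Gamma$ for every input, and then also for $\zeta_L$. So all matrices in the rest of the circuit are bounded by $\Gamma^{O(1)}$. The increment (\ref{guard}) or (\ref{check}) is therefore computed with a tiny error, from the values that the inputs have during the execution.

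\smallskip
\emph{Step 3: the private block.} In this step and the next we look at the path $(e_j)$ and the points $X_j$. Consider a maximal stretch of edges of one type $k$. All increments are at most $3/\si$. By (\ref{guard}), every value of $z$, $z'$ or $a-a^0$ that is read by a guard is at most $\nu^{1/5}$.

Each value of $z$ or $z'$ in the stretch is read by a guard, except the first value of $z$ and the last value of $z'$. The values of $a$ before and after each table edge are read by guards as well. So all increments of guards and checking tables are at most $3\nu^{1/5}$, except possibly on the first and the last guard edges. Using (\ref{guard}) and (\ref{check}) again, we find that the quantities read on all these edges are at most $\eta'$. That is, the alarms read are within $\eta'$ of $0$, the vector $a$ is within $\eta'$ of $a^0$, each check finds a rule within $\eta'$, and $|\zeta_L|\le\eta'$.

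In particular, $a_4$ forces each gadget to end after at most two passages through its table. So the path is a sequence of complete letters, and all their checks are made.

The values not covered so far are those of $Z_k$ at the two ends of the stretch. They are read by the checks of the adjacent letters, of type $k\pm1$, during which $Z_k$ does not change by Step~1. The rules of the handover letters prescribe the position of the new private block, and zero for its other registers. The rule at that position prescribes zero alarms for the old private block. Hence, throughout the stretch, $z$, $z'$ and $a$ are within $2\eta'$ of their coarse values, and each gadget is traversed as described in \S\ref{systems}.

\smallskip
\emph{Step 4: the path obeys the program.} By Step~3, each letter of the path is prescribed by the flowchart at the current position. An exit is taken only if its test holds to within $\eta'$.

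Within one type, every cycle of the flowchart belongs to a repetition, and each turn of a repetition moves a counter in a fixed direction. The counters are bounded by $1/\si$, and the repetitions are nested to depth at most eight. By induction on the depth, a stretch has length at most $\Gamma^{O(1)}$. So it begins with a handover, where the counters are within $2\eta'$ of $0$, and their total drift during the stretch is tiny. Rounding them, we can apply Lemma~\ref{runs}. Thus the path $(e_j)$ is itself a sequence of words, and the private position and counters are within $2\eta'$ of their coarse values.

At a read node, $|\zeta_{L_i}|\le\eta'$ gives $|x_2-\tau i|\le2\tau\eta'$. This holds throughout the letter, since $x_2\in Z_{k+1}$. So (\ref{slab}) is satisfied with a margin.

\smallskip
\emph{Step 5: the public blocks.} The bits of the branches are bounded by Step~3. So the signal circuits are accurate, and they restore their accumulators. Each letter checks each public block twice, once in each round, and finds it within $\eta'$ of its coarse value. Between these two readings, by Step~1, the registers of the block are constant or non-decreasing, up to tiny errors. Hence, at the moment between the two rounds, \emph{all} registers of $X_j$ are within $2\eta'$ of their coarse values.

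From that moment on, Theorem~\ref{renorm} applies. The charts differ from affine ones by tiny terms, and the coordinate $Y$ is tiny. So $X_{j+1}=f_{e_j}(X_j)$ up to a tiny error, as long as $X_j\in\DD_{e_j}$. Until the corresponding moment of the next letter, the public registers are changed by at most one gate. So they stay within $C\eta'$ of their coarse values. Together with Steps 3 and 4, this shows by induction that $X_j\in\DD_{e_j}$, with a margin, for all $j$.
\end{proof}

Let $B=\{|x|\le\nu^{-7},\ |y|\le\rho/\nu\}$, on the sheet $o_0$.

\begin{thm}\label{local}
A system $F\in\UU$ has no periodic orbit. The forward orbit of every point of $B$ is defined for all times. These orbits, and all complete orbits, stay in $\DD'\times\{|y|\le\rho\}$.
\end{thm}

\begin{proof}
By Proposition~\ref{down}, a periodic orbit of $F$ gives a periodic orbit of $RF$ of at most half the period. Since $R\,\UU\subset\UU$, this cannot go on forever.

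A point of $B$ follows the initial word, within $\Gamma^{O(1)}\eps$ of its reference orbit, as in the proof of Theorem~\ref{renorm}. It arrives at the cut of $o_0$ with deviation at most $\si^2$. So it arrives in $\Psi_{o_0}(B)$. By Theorem~\ref{renorm}, if the orbit of $B$ is defined for $j$ steps under $RF$, then it is defined for at least $2j+1$ steps under $F$. By induction, it is defined for all times, for every system in $\UU$. The last assertion follows from Theorem~\ref{renorm} and Proposition~\ref{down}.
\end{proof}

\section{Flows without closed orbits}\label{flows}

We first realize a system by a diffeomorphism, and then suspend it in a plug. We use the persistence of $r$-normally hyperbolic invariant manifolds \cite{HPS,Fe}. Under $C^r$-small perturbations, such a manifold has a $C^r$-close continuation, which contains all the orbits that stay near it forever. In the normally attracting case, every nearby orbit is asymptotic to a nearby orbit on it. For a normally repelling manifold one may allow a boundary along which the flow points inward.

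\subsection{The H\'enon-like diffeomorphism}
Let $p\ge121$, and give $y$ the dimension $p-120$. Place the sheets far apart in $\R^p$. The domain of the system becomes a finite union $\NN$ of disjoint compact convex boxes. On each box put
$$
G(x,y)=(f_e(x),\ y_0+by),
$$
where the centers $y_0$ are small and distinct, and $b>0$ is much smaller still. On the boxes of a fold edge, replace the coordinates $(x_1,y_1)$ of the image with
$$
(x_1^2+by_1,\ \ y_{0,1}+bx_1),
$$
as in the H\'enon family. All other maps $f_e$ are diffeomorphisms, so $G$ is an embedding of $\NN$. Changing the sign of $b$ in the $y_1$-component where necessary, we make it preserve orientation. By the disk theorem, it extends to a diffeomorphism $G$ of $\R^p$ that is isotopic to the identity with compact support.

All maps $C^r$-close to $G$ define systems in $\UU$. Let $\NN_1=\DD'\times\{|y|\le\rho\}$, and let $\NN_0$ be a compact neighborhood of $\NN_1$ in the interior of $\NN$.

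\subsection{The plug}

\begin{prop}\label{plug}
There is a smooth nonsingular field on $D^{p+1}\times[-4,4]$, equal to the vertical field $\partial_h$ near the boundary, and an open set in the bottom face, with the following property. Every $C^r$-close field has no closed orbit in the plug, and its orbits through that open set stay in the plug forever.
\end{prop}

\begin{proof}
Embed $S^1\times\R^p$ in the interior of $D^{p+1}$, with coordinates $(\vartheta,\zeta)$. Let $W$ be a field on it with $\dot\vartheta=1$ and return map $G$ on $\{\vartheta=0\}$. We take $W=\partial_\vartheta$ for $0\le\vartheta\le1/2$ and for large $|\zeta|$. Choose a smooth function $0\le\psi\le1$ on $D^{p+1}$ such that:
\begin{itemize}
\item $\psi=0$ along the full turn of every orbit that starts in $\{0\}\times\NN_0$;
\item $\psi=1$ for $1/8\le\vartheta\le3/8$ and $\zeta\notin\NN$;
\item $\psi=1$ for large $|\zeta|$ and outside the solid torus.
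\end{itemize}
Cut off $W$ in the last region by a function of $|\zeta|$. For $|h|\le2$ consider the field
$$
W+\bigl(\Lambda(h^2-1)+C\psi\bigr)\,\partial_h .
$$
Interpolate it to $\partial_h$ near the boundary, keeping $\dot h>0$ for $|h|>1$ and where $W$ is cut off. Take $\Lambda$ so large that $e^{2\Lambda}>\|DG^{\pm1}\|^{r}$. Then take $C>\Lambda$ so large that an orbit with $h\ge-1$ and $\zeta\notin\NN$ at $\vartheta=0$ has $h>1$ before $\vartheta=1/2$. The field is nonsingular.

An orbit that stays in the plug for all times has $|h|\le1$. So it crosses $\vartheta=0$ only in $\NN$, and then by Theorem~\ref{local} only in $\NN_1$. Along such an orbit, $\dot h=\Lambda(h^2-1)$. A Hausdorff limit of closed orbits of nearby fields is invariant and chain transitive. Hence any such closed orbit crosses $\vartheta=0$ only near $\NN_1\times\{1\}$, or only near $\NN_1\times\{-1\}$.

Near each of these two sets, the return map is the product of $G$ with an expansion or a contraction in $h$. By a cut-off, the perturbed return map extends from there to a small perturbation of this product on $\R^p\times\R$. The latter has an invariant graph over $\R^p$, on which it is $C^r$-close to $G$. A closed orbit would give a periodic orbit on this graph and inside $\NN$. This contradicts Theorem~\ref{local}.

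Now take a point with $\vartheta=0$, with $\zeta$ at the center of $B$, and with $h$ slightly less than $-1$. For all nearby fields, the orbits near this point are asymptotic to orbits on the attracting graph that start in $B$. By Theorem~\ref{local}, they stay in the plug. Since $\dot h>0$ for $h<-1$, the backward orbit of our point reaches the bottom face. A small neighborhood of the point where it does so is the required open set.
\end{proof}

\begin{thm}\label{attractor}
For $s\ge122$ there is a smooth nonsingular field on $S^1\times D^s$, equal to $\partial_t-\zeta\cdot\partial_\zeta$ near the boundary, such that no $C^r$-close field has a closed orbit.
\end{thm}

\begin{proof}
Start with the field $\partial_t-\zeta\cdot\partial_\zeta$. Insert the plug, with $p=s-1$, in a small flow box inside $\{0<t<1/2,\ |\zeta|<1/2\}$. Choose the flow box so that the circle $\zeta=0$ enters it in the open set of Proposition~\ref{plug}. For $1/2<t<1$ and $|\zeta|<0.8$, increase the radial contraction so much that all orbits through $\{t=1/2,\ |\zeta|\le3/4\}$ next enter the plug in a compact part of that open set.

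For a nearby field, a closed orbit lies in $\{|\zeta|\le3/4\}$. If it crosses $t=1/2$, it is then captured by the plug and never crosses $t=1/2$ again. If it does not, it lies in the plug. Both cases are impossible.
\end{proof}

The field enters the solid torus along the boundary. So the maximal invariant set is an attractor, and it stays free of closed orbits under perturbation. The proof also works if the ends of $[0,1]\times D^s$ are glued by a reflection.

\subsection{Closed manifolds}

\begin{thm}\label{main}
Let $\mathcal M$ be a closed connected smooth manifold with $\chi(\mathcal M)=0$ and $\dim\mathcal M\ge244$. Then $\mathcal M$ carries a $C^\infty$ vector field such that no $C^r$-close vector field has a zero or a closed orbit. The integer $r$ does not depend on $\mathcal M$.
\end{thm}

\begin{proof}
By Asimov's theorem \cite{As}, a closed manifold of dimension at least four with $\chi=0$ has a round handle decomposition and a nonsingular Morse--Smale field. Near each of its finitely many closed orbits, this field has the form
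$$
\partial_t-\zeta\cdot\partial_\zeta+u\cdot\partial_u,\qquad (\zeta,u)\in D^s\times D^{s'},
$$
possibly twisted by reflections. There are no cycles among the closed orbits. So we can take these neighborhoods so small that they are linearly ordered, and an orbit that leaves one of them can enter only later ones.

Since $s+s'\ge243$, one of $s,s'$ is at least $122$. Reversing time in the given neighborhood if necessary, assume that it is $s$. For small $|u|$, replace the $(t,\zeta)$-component with the field of Theorem~\ref{attractor}. For small $|u|$ and $|\zeta|\le0.9$, replace $u\cdot\partial_u$ with $\Lambda'u\cdot\partial_u$. Interpolate to the original field near the boundary of the neighborhood, so that $|u|$ strictly increases wherever $u\ne0$. The new field is nonsingular, and its chain recurrent set lies in the union of the solid tori $\{u=0,\ |\zeta|\le3/4\}$.

If $\Lambda'$ is large, $\{u=0,\ |\zeta|\le0.9\}$ is an $r$-normally repelling manifold with the flow pointing inward along its boundary. A closed orbit of a nearby field stays close to the chain recurrent set. So it lies on the continuation of one of these manifolds. There the field is $C^r$-close to that of Theorem~\ref{attractor}, and it has no closed orbit.
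\end{proof}

\section{Open Problems}\label{problems}

The following questions are not reached by our method.

\begin{enumerate}
\item Is there an open set of smooth vector fields without closed orbits on $S^3$? What is the smallest dimension in which Theorem~\ref{main} holds?
\item Does Theorem~\ref{main} hold with $r=2$? By \cite{P}, it fails for $r=1$.
\item Is there an open set of smooth diffeomorphisms of a closed manifold without any periodic point? In discrete time a plug would have to capture a whole fundamental domain of an invariant circle.
\item Can a volume-preserving flow be stably free of closed orbits?
\item Does the renormalization of dissipative maps of the plane always have an unstable direction, as it does at the fixed point of \cite{CLM}?
\end{enumerate}

\section{Appendix: Jets}

Two facts about jets were used in \S\ref{cancel} and \S\ref{routines}. The ground field is $\Q$ or $\F$, and there are at least four variables. We recall Anders\'en's lemma \cite{An} (see also \cite{FK}): the homogeneous divergence-free polynomial fields of degree $j$ are spanned by the shear fields $l(x)^ju$, where $l$ is linear and $l(u)=0$. By Zariski density, $l$ and $u$ may be taken rational.

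\begin{lem}\label{jets}
Let $\psi$ act on $x_1$ alone, with $\psi(0)=0$, $\psi'(0)=1$ and $\psi''(0)\ne0$. Every jet $\Phi$ with $\det D\Phi(0)=1$ is a product of linear shears, $q$ and $\psi$, without inverses of $q$ or $\psi$. Here $q$ may be replaced by $q^N$.
\end{lem}

\begin{proof}
Linear shears generate $\SL$, and the maps $x_1\pe cx_2x_3$ with $c\ne0$ are all conjugate under $\SL$. By (\ref{BOC}) with the input $x_2$, we obtain $x_1\pe x_2^{j-1}x_3$. A commutator with $x_3\pe x_2$ gives $x_1\pe x_2^j$. Conjugating, we obtain all the maps $x\mapsto x+l(x)^ju$ with $l(u)=0$. If a jet tangent to the identity has Jacobian $1$, its lowest non-linear term is divergence-free. By Anders\'en's lemma and induction on the degree, we obtain all jets with Jacobian $1$.

Suppose that $\Jac\Phi$ has a non-zero linear part. Solve $\psi'(h)=\Jac\Phi$ for a function $h$, which then has a non-zero linear part. Complete $h$ to an invertible jet with first coordinate $h$, and correct its Jacobian by an integration in the second coordinate. This gives a jet $\Psi=(h,\dots)$ with Jacobian $1$. Then $\Phi\circ(\psi\circ\Psi)^{-1}$ has Jacobian $1$, and we are done. If $\Jac\Phi$ has zero linear part, apply this argument to $\Phi\circ\psi^{-1}$.
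\end{proof}

\begin{lem}\label{span}
The maps $u\mapsto\Phi^*u$, for rational jets $\Phi$ with $\det D\Phi(0)=1$, span the space of linear maps from constant fields to $V$.
\end{lem}

\begin{proof}
The matrices $A\in\SL(\Q)$ span all matrices. If $\Phi=A^{-1}\circ(\id+H)$ with $H$ homogeneous of degree $j+1\ge2$, then
$$
\Phi^*u=Au-DH\cdot Au+\text{terms of degree greater than }j.
$$
The maps $u\mapsto DH\cdot Au$ span the maps $u\mapsto u_l\,\partial_iH$, hence all linear maps into the homogeneous fields of degree $j$. Downward induction on $j$ completes the proof.
\end{proof}

\section{List of special notations}\label{list}

\begin{itemize}
\item[] $\nu,\tau,\rho,\si,\kappa,\eta,M,\Gamma,\eps$: scales; negligible quantities, \S\ref{notation}
\item[] $Z_k$; $S$, counters, $a$, $z$, $z'$: blocks and their registers, \S\ref{systems}
\item[] gates, ticks, handovers: the letters; guards, tables, gadgets, \S\ref{systems}
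\item[] $f_e$, $\bar f_e$: the map of an edge and its simplified form; coarse point, deviation $\xi$, \S\ref{systems}
\item[] strings, loops, relators, drift, reduced error; commands, $N$, $H$, \S\ref{cancel}
\item[] $\alpha^k$: the change of variable absorbing coboundaries; routines, frames, \S\ref{routines}
\item[] $\bc_k$: the uncorrected error of the small translation, \S\ref{routines}
\item[] $\E_{ij}$, $\chi$, $\rd$: ingredients of circuits; brackets, size test, \S\ref{words}
\item[] $W_e$, $\Pi_e$, $p_Q$: the word of an edge, the code of its circuit, a cut point, \S\ref{words}
\item[] $\DD$, $\DD'$: the domain and the neighborhood of the reference orbits, \S\ref{words}
\item[] $\BB_j$, $\VV$, $\UU$: sets of errors and of systems, \S\ref{contraction}
\item[] $\Psi_Q$, $R$, $T$: the chart, the renormalization, its first-order error, \S\ref{contraction}
\end{itemize}

\end{document}
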